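\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Non-removable isolated singularities of\\ embedded minimal surfaces in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth, conformally flat metric on $\R^3$, as close as desired to the Euclidean one, and a properly embedded minimal surface in the complement of a point which does not extend across that point. Thus the isolated singularity conjecture of Gulliver and Lawson fails in smooth Riemannian three-manifolds. More generally, any closed subset of a line is the singular set of an embedded minimal surface for such a metric.
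\end{abstract}

\section{Introduction.}

Can an embedded minimal surface in a three-manifold have an isolated singular point? The \emph{isolated singularity conjecture} of Gulliver and Lawson predicts that it cannot: a minimal surface properly embedded in a ball minus its center should have smooth closure. See \cite{GL}, the end of Section~5 of \cite{MPR}, and Conjecture~15.2 of \cite{MPT}. The conclusion is known for surfaces of finite topology (Choi and Schoen \cite{CS}) and for stable surfaces \cite{GL}. By the Local Removable Singularity Theorem of Meeks, P\'erez and Ros \cite{MPR}, it also holds when the norm of the second fundamental form times the distance to the center is bounded. These results are valid in every smooth Riemannian three-manifold. We show that in this generality the conjecture itself is false.

We first fix some notation. Points of $\R^3$ are written $(x,z)$, where $x=x_1+ix_2\in\mathbb{C}=\R^2$, and the vertical axis $Z=\{x=0\}$ is identified with $\R$. The Euclidean metric is $\langle,\rangle$ and its open balls are $\B(p,r)$. We put $\omega=e^{2\pi i/3}$ and
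\[
n_0=1,\quad n_1=\omega,\quad n_2=\omega^2,\quad n_3=e^{i\beta},\qquad y_j=\langle x,n_j\rangle,\qquad P_j=\{y_j=0\},
\]
where $\beta>0$ is a small angle, fixed in Lemma~\ref{trinoid}. The $P_j$ are four distinct planes containing $Z$. Their union is denoted by $\mathcal{C}$.

\begin{theorem}[Non-removable Singularity Theorem]\label{main}
Given $m\in\N$ and $\eta>0$, there exist $\psi\in C^\infty(\R^3)$ with $\|\psi\|_{C^m}<\eta$, and a connected, properly embedded surface $M\subset\R^3-\{\vec 0\}$, such that:
\begin{enumerate}
\item $M$ is minimal for the metric $e^{2\psi}\langle,\rangle$, and $\psi$ vanishes to infinite order at $\vec0$.
\item $M$ has infinite genus in every neighborhood of $\vec 0$, and its unique tangent cone at $\vec 0$ is $\mathcal C$ with multiplicity one.
\end{enumerate}
In particular, $M$ does not extend across $\vec 0$ as a smooth surface, or as a branched immersed one.
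\end{theorem}

So the curvature hypothesis in the theorem of Meeks, P\'erez and Ros cannot be omitted, even for a single properly embedded leaf. The conjecture is most often stated for the Euclidean ball, and we do not decide that case, or the case of real analytic metrics. Theorem~\ref{main} does show that a proof in those cases has to use a property of the metric which is destroyed by $C^\infty$-small conformal changes.

The same construction prescribes the singular set. Theorem~\ref{main} is the case $K=\{\vec 0\}$ of the next result.

\begin{theorem}[Prescribed Singular Set Theorem]\label{closed}
Let $K\subset Z$ be closed, $K\neq\emptyset,Z$. Given $m\in\N$ and $\eta>0$, there exist $\psi\in C^\infty(\R^3)$ with $\|\psi\|_{C^m}<\eta$, vanishing to infinite order on $K$, and a connected, properly embedded surface $M\subset\R^3-K$, such that:
\begin{enumerate}
\item $M$ is minimal for $g=e^{2\psi}\langle,\rangle$. It has locally finite area in $\R^3$ and defines a stationary integral varifold in $(\R^3,g)$.
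\item At each point of $K$ the unique tangent cone of $M$ is $\mathcal C$ with multiplicity one. Hence the singular set of $\overline M$ is exactly $K$.
\item $M$ has infinite genus in every neighborhood of each boundary point of $K$ in $Z$.
\end{enumerate}
\end{theorem}

For instance, the singular set can be a Cantor set of any Hausdorff dimension in $[0,1]$. The two excluded sets are realized by a plane and by $\mathcal C$.

The closest earlier work is by De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS}, following \cite{DHS}. For smooth metrics they construct \emph{immersed} minimal hypersurfaces with infinite topology at an isolated point where the tangent cone is flat. The paper \cite{DHLS} treats hypersurfaces of dimension at least three, reports a two-dimensional example of multiplicity three from its sequel, and asks whether such examples can be embedded. Our surfaces are embedded, but their tangent cones are not flat. Simon \cite{S} prescribed arbitrary closed subsets of a linear subspace as singular sets of stable hypersurfaces, for nearly Euclidean smooth metrics in ambient dimension at least nine; see also Halavati and Spolaor \cite{HS}. Those two constructions use minimal cones with an isolated singularity, which do not exist in $\R^3$. From all these papers we take the idea of placing Euclidean models at rapidly decreasing scales and absorbing the errors in the metric.

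The difficulty is embeddedness. Self-intersections of a minimal surface are usually removed by inserting Scherk's singly periodic surfaces, as in the work of Kapouleas \cite{K1,K2}. Along a curve of intersection, a conservation law (Assertion~\ref{law}) determines the size of the Scherk handles from the angle of intersection, up to one constant factor. The handles therefore cannot shrink along a transverse curve that runs into the singular point. We get around this by breaking all curves of intersection into closed loops. A small trinoid, crossed by a plane, joins two such curves to each other. Desingularizing the resulting loops reconnects the other curves at the triple points, and this creates new loops. After three rounds no intersections remain.

Section~\ref{sec2} contains definitions and the facts we need about plane sections of the trinoid and of Scherk's surfaces. In Section~\ref{sec3} we remove a very small mean curvature by a conformal change of metric. Section~\ref{sec4} proves the main technical result, a desingularization theorem along loops which may pass through triple points. Theorem~\ref{closed} is proved in Section~\ref{sec5}, and Section~\ref{sec6} gives examples in closed three-manifolds.

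\section{Definitions and two classical examples.}\label{sec2}

All ambient metrics on $\R^3$ below are conformal to $\langle,\rangle$, with a conformal factor whose logarithm is bounded in every $C^m$. The mean curvature of a surface with local unit normal $\nu$ is $H=\operatorname{div}\nu$. If $H$ and $\nu$ are computed in a metric $g$, then the surface is minimal for $e^{2\psi}g$ exactly when
\begin{equation}\label{conf}
H+2\nu(\psi)=0.
\end{equation}
We fix an even smooth function $\chi\colon\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

\begin{definition}
A properly immersed surface $S$ in an open set $U\subset\R^3$ is \emph{in general position} if near each of its points, in suitable coordinates, it consists of one, two or three coordinate planes, each covered once. Its multiple points form immersed curves, continued straight through the triple points, which we call \emph{double curves}. A \emph{simple loop} is a closed double curve that passes at most once through each point. A simple loop may contain triple points.
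\end{definition}

\subsection{The trinoid.}

The trinoid $\cT$ of Jorge and Meeks \cite{JM} is the complete minimal immersion of the Riemann sphere minus $\{1,\omega,\omega^2\}$ given by
\[
(x_1,x_2,z)=(0,0,3)+9\re\int_0^w\big(1-w^4,\,-i(1+w^4),\,2w^2\big)\frac{dw}{(1-w^3)^2}.
\]
Differentiation verifies that $y_j(w)=y_0(\omega^{-j}w)$ for $j=1,2$, and that
\begin{equation}\label{tri}
z=3\,\frac{1-|w|^6}{|1-w^3|^2},\qquad y_0=1-\re q-2\log|q|,\qquad\text{where } q=\frac{(1-w)^2}{1+w+w^2}.
\end{equation}
The map $w\mapsto1/\bar w$ induces the reflection in $\{z=0\}$. In a stereographic coordinate the Gauss map is $w^2$, and the normal is horizontal exactly when $|w|=1$.

On $P_j$ we use the coordinates $t=\langle x,in_j\rangle$ and $z$. For $j=0,1,2$, the end at $\omega^j$ is catenoidal, and is a graph $y_j=h(t,z)$ over an exterior domain in $P_j$. With $R=\sqrt{t^2+z^2}$, formula \eqref{tri} gives
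\begin{equation}\label{end}
h=4\log R+O(1),\qquad|\nabla^mh|\le C_mR^{-m}\quad(m\ge1).
\end{equation}
Call these three ends sheets $0,1,2$, and call $P_3$ sheet $3$. If $0<\beta<\pi/6$, then outside a compact set sheets $i$ and $j$ meet in one upper and one lower arc, both graphs over $Z$. We label these arcs $ij$.

\begin{lemma}\label{trinoid}
There is $\beta\in(0,\pi/6)$ such that $\cT\cup P_3$ is in general position and has no triple points, and such that the upper arcs $13$ and $23$ are the two ends of one double curve contained in $\{z>0\}$. By reflection, the lower arcs $13$ and $23$ are the ends of a double curve in $\{z<0\}$.
\end{lemma}

\begin{proof}
The density of $\cT$ at infinity is $3$, and $\cT$ is not a cone. By the monotonicity formula, no point has three preimages.

The function $q$ maps the unit disk conformally onto $\mathbb{C}-\big((-\infty,0]\cup[4,\infty)\big)$. The punctures divide the unit circle into three arcs. On the arc containing $-1$ we have $q\ge4$, so $y_0<0$. On the other two we have $q<0$, so $y_0=1+|q|-2\log|q|>0$. By rotational symmetry, the images of the three arcs are pairwise disjoint. They also miss $P_0$.

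We next check that $\cT$ meets itself transversely. Suppose that $w\neq w'$ have the same image and parallel normals. Then $w'=-w$ or $w'=\pm i/\bar w$. If $|w|\ne1$, we may assume $|w|<1$. The formula for $z$ excludes $w'=\pm i/\bar w$, and for $w'=-w$ it gives $\re w^3=0$. After a rotation, $\{w,w'\}=\{ir,-ir\}$ with $0<r<1$. This is impossible, because
\[
x_2(ir)=-x_2(-ir)=9\int_0^r\frac{(1+s^4)(1-s^6)}{(1+s^6)^2}\,ds>0 .
\]
If $|w|=1$, then $w$ and $w'$ lie on the same arc, so their arguments differ by $\pi/2$. Along $w=e^{i\theta}$ we have $dx/d\theta=-\tfrac92\,ie^{-2i\theta}/\sin^2(3\theta/2)$. Between $w$ and $w'$ this vector stays in an open half-plane, so the two images are distinct.

By \eqref{tri}, the equation $y_0=0$ reads $(\operatorname{Im}q)^2=e^{1-\re q}-(\re q)^2$. The right side is positive exactly when $\re q<1$. The solutions form a single curve, which meets the real axis only at $q=1$ and goes to infinity in both half-planes. Hence $\cT\cap P_0$ consists of a curve $\sigma\subset\{z>0\}$, running from end $1$ to end $2$, and its mirror image. The normal is not horizontal along $\sigma$. So the intersection is transverse, $\sigma$ never has a vertical tangent, and $x_2$ is strictly monotone on $\sigma$. It follows that no double point of $\cT$ lies on $P_0$.

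On the arcs $ij$, where $\{i,j,k\}=\{0,1,2\}$, we have $x/\log|z|\to-8n_k$ by \eqref{end}. Therefore $|x_1|\ge c|x|>0$ at all double points of $\cT$, for some $c>0$. For small $\beta$ the plane $P_3$ thus contains none of them. This plane is transverse to $\cT$ where $|w|\ne1$. For almost every $\beta$ it is also transverse where $|w|=1$, by Sard's theorem applied to $\arg x$ on the three arcs.

Finally, on each of the ends $1$ and $2$, the part of $\{y_3=0\}$ above a large fixed height is a single graph over $Z$, for all $\beta$ near $0$, including $\beta=0$. By transversality, the compact part of $\sigma$ that joins these two graphs persists for small $\beta$.
\end{proof}

\subsection{Scherk's surfaces.}

For $0<\alpha<\pi/2$, Scherk's singly periodic surface is the embedded minimal surface
\[
\Sigma_\alpha=\{(\xi,\varphi)\in\R^2\times\R\mid G_\alpha(\xi)=\cos\varphi\},\qquad
G_\alpha(\xi)=\cos^2\!\alpha\,\cosh\frac{\xi_1}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{\xi_2}{\sin\alpha}.
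\]
We use the following classical facts; see \cite{K1,K2}. The surface is connected and has infinite genus. Away from its axis $\{\xi=0\}$ it consists of four \emph{wings}. These are graphs which converge exponentially, with all derivatives, to half-planes parallel to the planes $\xi_2=\pm\xi_1\tan\alpha$. The Gauss map sends the quotient of $\Sigma_\alpha$ by its period diffeomorphically onto the sphere minus four points of the equator.

A \emph{Scherk surface for} two transverse planes $A,B$ is the image of some $\Sigma_\alpha$ under a similarity that takes the planes $\xi_2=\pm\xi_1\tan\alpha$ to $A,B$. One can always take $\alpha\le\pi/4$, because exchanging $\xi_1$ with $\xi_2$ and adding $\pi$ to $\varphi$ turns $\Sigma_\alpha$ into $\Sigma_{\pi/2-\alpha}$.

\begin{lemma}\label{cap}
Let $(A,B,C)$ be planes through $\vec0$ with linearly independent normals, sufficiently close to $(P_1,P_3,P_0)$ or to $(P_0,P_1,P_2)$. Let $\Sigma$ be a Scherk surface for $A,B$ which is transverse to $C$. Then the two upward ends of $\Sigma\cap C$ lie on one component of $\Sigma\cap C$, and the two downward ends lie on another.
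\end{lemma}

\begin{proof}
The curve $\Sigma\cap C$ has one end on each wing. These ends are asymptotically parallel to the lines $A\cap C$ and $B\cap C$, which are almost vertical, as is the axis of $\Sigma$. So it is enough to find a plane orthogonal to the axis that misses $\Sigma\cap C$.

Normalize so that $\Sigma=\Sigma_\alpha$ with $\alpha<\pi/4$, and let $C$ meet the axis at $\varphi=\varphi_0$. The slices of $C$ at heights $\varphi\in[\varphi_0-\pi,\varphi_0+\pi]$ are lines in the $\xi$-plane. They are uniformly close to the line $\Lambda$ through the origin given by the limiting triple of planes.

For $(P_1,P_3,P_0)$ we have $2\alpha=\pi/3+\beta$, and $P_0$ passes through the interior of the acute wedges. So on $\Lambda$ we have $|\xi_2|/\sin\alpha=\lambda|\xi_1|/\cos\alpha$ with $\lambda<1$. Hence $G_\alpha\ge\cos2\alpha>-1$ on $\Lambda$, and $G_\alpha\to+\infty$ in a sector around $\Lambda$. The inequality $G_\alpha>-1$ persists for nearby lines and angles. Any height in the above interval with $\cos\varphi=-1$ gives the required plane.

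For $(P_0,P_1,P_2)$, the plane $P_2$ bisects the obtuse wedges, so $\Lambda=\{\xi_1=0\}$. Here $G_\alpha\le\cos 2\alpha<1$ on $\Lambda$, and $G_\alpha\to-\infty$ in a sector around $\Lambda$. We use a height with $\cos\varphi=1$.
\end{proof}

\section{Surfaces which are minimal up to a negligible error.}\label{sec3}

Fix a metric $g$ and an open set $U\subset\R^3$. We consider a properly immersed surface $S\subset U$ and a Lipschitz function $\varrho\colon U\to(0,1]$, both depending on a small parameter $\ve>0$. A bound is \emph{uniform} if it depends neither on $\ve$ nor on the point. We assume that the Lipschitz constant of $\varrho$ is uniform. A function or section $f$, on $S$ or on $U$, is \emph{negligible} if there are uniform constants $C_{m,n}$ with
\[
|\nabla^mf|\le C_{m,n}\,\ve\varrho^{\,n}\qquad\text{for all }m,n\ge0.
\]

\begin{lemma}[Correction Lemma]\label{corr}
Suppose that the mean curvature $H$ of $S$ is negligible, and that the following holds for a uniform $c>0$.
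\begin{itemize}
\item[\rm(G)] For each $p\in\operatorname{supp}H$, the ball $B_p=\B(p,c\varrho(p))$ lies in $U$. After dilation by $1/\varrho(p)$, it has coordinates $(f_1,f_2,f_3)$ in which $S$ is $\{f_1=0\}$ or $\{f_1f_2=0\}$, and all derivatives of the coordinate map and of its inverse are uniformly bounded.
\end{itemize}
Then for small $\ve$ there are a negligible normal section over $S$ and a negligible $\psi\in C^\infty(U)$, both vanishing outside $\bigcup_pB_p$, such that the graph $S'$ of the section is minimal for $e^{2\psi}g$. The surfaces $S$ and $S'$ have the same multiple points, and the same tangent planes at these points.
\end{lemma}

\begin{proof}
By Whitney regularization we may replace $\varrho$ by a comparable smooth function with $|\nabla^m\varrho|\le C_m\varrho^{1-m}$. Negligibility is not affected by the loss of fixed powers of $\varrho$, so all estimates can be made in the dilated balls. Let $c'\ll c$ be a small uniform constant.

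We first make the mean curvature vanish to second order along the double curves. On each sheet through a double curve take Fermi coordinates $(d,s)$, where $d$ is the signed distance to the curve. Consider the normal graph of
\[
v=\chi\big(d/c'\varrho(s)\big)\,\big(a(s)d^2+b(s)d^3\big).
\]
Along $d=0$, its mean curvature $H'$ satisfies
\[
H'=H-2a,\qquad \partial_dH'=\partial_dH-6b+Q(a,a').
\]
Here $Q$ is a polynomial without constant term, whose coefficients have uniformly bounded derivatives after dilation. Choose $a$, and then $b$, so that both expressions vanish. These functions are negligible, and they vanish off $\operatorname{supp}H$. The vector $v\nu$ does not depend on the signs of $d$ and $\nu$, so it is a global negligible section. Let $S'$ be its graph.

By (G), in each $B_p$ the perturbed sheets are embedded, and they meet only along the original double curve, where $v$ and $\nabla v$ vanish. The function $H'$ is negligible, it vanishes with its first derivatives on the double curves, and $S'$ satisfies (G) with a smaller constant.

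Cover $\operatorname{supp}H'$ by balls $B=\B(p,c'\varrho(p))$, $p\in\operatorname{supp}H'$, with bounded overlap. Take functions $\theta_B\in C^\infty_c(B)$, with uniformly bounded derivatives after dilation, whose sum is $1$ on $\operatorname{supp}H'$. Suppose that two sheets $\{f_1=0\}$ and $\{f_2=0\}$ of $S'$ meet $B$. Orient the $i$-th sheet by $\nabla f_i$, and let $h_i=H'/|\nabla f_i|$ on it, regarded as a function of the other two coordinates. Put
\[
\psi_B=-\tfrac12\big(f_1\,h_1(f_2,f_3)+f_2\,h_2(f_1,f_3)\big).
\]
If only one sheet meets $B$, keep only its term. Since $h_1$ vanishes to second order at $f_2=0$, the first term vanishes with its gradient on the second sheet, and conversely. Therefore $\psi_B=0$ and $2\nu(\psi_B)=-H'$ on $S'\cap B$. The function $\psi=\sum_B\theta_B\psi_B$ is negligible and satisfies \eqref{conf} on $S'$.
\end{proof}

\section{Desingularization along a simple loop.}\label{sec4}

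For a fixed metric, Kapouleas \cite{K2} has outlined a general desingularization theorem, which assumes nondegeneracy conditions and excludes triple points. We do not use that theorem. Since we may change the metric, a formal solution is enough, and the construction becomes local.

\begin{proposition}\label{des}
Let $S$ be a $g$-minimal surface in general position in a simply connected open set $U\subset\R^3$. Let $\gamma$ be a simple loop of $S$, and let $W$ be a sufficiently thin tube around $\gamma$. For a sequence $\ell\to0$ there are functions $\psi_\ell\in C_c^\infty(W)$, tending to $0$ in every $C^m$, and surfaces $S_\ell$ in general position, minimal for $e^{2\psi_\ell}g$ and equal to $S$ outside a compact subset of $W$, with the following properties.
\begin{enumerate}
\item $S_\ell\cap W$ is the union of a connected embedded surface of positive genus and of pairwise disjoint embedded disks, one for each triple point on $\gamma$. In particular, it has no triple points. Its area tends to that of $S\cap W$.
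\item In the disk corresponding to a triple point $p$, the double curves of $S_\ell$ are finitely many closed curves and two arcs. The arcs join in pairs the four branches of double curves of $S$ that enter $W$ along this disk. The pairing is that of the four ends of $\Sigma\cap C$. Here $\Sigma$ is a Scherk surface for the tangent planes at $p$ of the two sheets containing $\gamma$, and $C$ is the third tangent plane, which is transverse to $\Sigma$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. Since $U$ is simply connected, the components of $U-S$ can be colored black and white so that the color changes across each sheet. Take Fermi coordinates $(x,s)$ on $W=\{|x|<\rho\}$, where $s$ is arc length on $\gamma$ and the $x_1$-axis bisects the black wedges. In this section $x$ denotes this normal coordinate. Then $g_{ij}=\delta_{ij}+O(|x|)$. Going once around $\gamma$ may replace $x$ by $-x$. This is harmless, since $G_\alpha$ is even.

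The set $S\cap W$ consists of four half-sheets bounded by $\gamma$, and of one disk transverse to $\gamma$ at each triple point. The half-sheets have conormals $\mathbf t(s)=(\pm\cos\alpha(s),\pm\sin\alpha(s))$. Write $x=t\,\mathbf t(s)+y\,\mathbf n(s)$, with $\mathbf n$ the unit vector orthogonal to $\mathbf t$ that points into the black wedge. Each half-sheet is then a graph
\[
y=u^0(t,s)=O(t^2),\qquad t\ge0 .
\]
Functions of $s$ attached to the half-sheets, or later to the wings, are understood to be defined on the four-sheeted covering of $\gamma$ formed by the conormals.

\subsection{The equation in two scales.}

Let $E$ be the bundle over $\gamma$ with coordinates $(\xi,\varphi,s)$, where $\xi\in\R^2$ is a normal vector and $\varphi\in\R/2\pi\mathbb Z$. Consider a hypersurface $\cS=\{F=0\}\subset E$ whose slices $\cS_s$ are regular, a function $k(s)>0$, and a phase $\Phi(s)$ with $\Phi'=k/\ell$. These data define a surface
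\begin{equation}\label{real}
\{(\ell\xi,s)\mid(\xi,\Phi(s),s)\in\cS\}
\end{equation}
in $W$. Put $D_1=\partial_{\xi_1}$, $D_2=\partial_{\xi_2}$ and $D_3=k\partial_\varphi+\ell\partial_s$. By the chain rule, $\ell$ times the mean curvature of \eqref{real} is the value at $\varphi=\Phi(s)$ of the following function on $\cS$:
\[
\cH=\frac1{\sqrt{g}}\,D_iN^i,\qquad N^i=\sqrt g\,\frac{g^{ij}D_jF}{|DF|},\qquad|DF|^2=g^{ij}D_iF\,D_jF .
\]
Here $\sqrt g=(\det g_{ij})^{1/2}$, and the metric is evaluated at $(\ell\xi,s)$.

The function $\cH$ does not involve $\Phi$, and it is smooth in $\ell$ at $\ell=0$. For $\ell=0$ it is the mean curvature of the slice $\cS_s$ in the flat metric $|d\xi|^2+k^{-2}d\varphi^2$. Let $\nu_3$ be the component of the unit normal of the slice in the $\varphi$-direction, and let $dA$ be its area element, both in this flat metric. With the orientation given by $F$, the form $\Omega=d\xi_1\wedge d\xi_2$ restricts to $\nu_3\,dA$.

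The next identity is the conservation of wave action in Whitham's averaging method \cite{W}, written for the area functional.

\begin{assertion}\label{law}
For every compactly supported smooth function $\theta(\xi)$,
\begin{equation}\label{cons}
\ell\,\frac{d}{ds}\int_{\cS_s}\theta N^3\,\Omega=\int_{\cS_s}\big(\theta\sqrt g\,\cH+N^1D_1\theta+N^2D_2\theta\big)\,\Omega .
\end{equation}
\end{assertion}

\begin{proof}
We have $N^iD_iF=\sqrt g\,|DF|$. Since $g$ and $k$ do not depend on $\varphi$, we also have $N^iD_iF_\varphi=\partial_\varphi(\sqrt g\,|DF|)$. With $\delta$ the Dirac distribution, these two identities give
\[
D_i\big(\delta(F)F_\varphi N^i\big)-\partial_\varphi\big(\delta(F)\sqrt g\,|DF|\big)=\delta(F)F_\varphi\sqrt g\,\cH .
\]
Multiply by $\theta$ and integrate in $(\xi,\varphi)$. The $\varphi$-derivatives integrate to zero, and $\delta(F)F_\varphi\,d\xi\,d\varphi$ is integration of $\Omega$ over $\cS_s$.
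\end{proof}

\subsection{A formal solution.}

The surface $\Sigma_{\alpha,k}=\{G_\alpha(k\xi)=\cos\varphi\}$ is minimal for $|d\xi|^2+k^{-2}d\varphi^2$. By scaling,
\begin{equation}\label{J}
\int_{\Sigma_{\alpha,k}}\nu_3^2\,dA=\frac{J(\alpha)}{k^2},
\end{equation}
where $J$ is smooth and positive. Set $k_0(s)=J(\alpha(s))^{1/2}$, and let $\cS_0\subset E$ have slices $\Sigma_{\alpha(s),k_0(s)}$. Write $\xi=T\mathbf t+Y\mathbf n$. Each wing of $\cS_0$ is a graph
\[
Y=b(s)+r_0(T,\varphi,s),\qquad T\ge T_0,
\]
where $r_0$ decays exponentially with all its derivatives.

Call a function on $\cS_0$ \emph{decaying} if on the wings it is $O(T^{-n})$ for every $n$, together with all its derivatives in $(T,\varphi,s)$. Call it \emph{asymptotically affine} if on each wing it is the sum of a function $b_1(s)+c_1(s)T$ and a decaying function. Let $L$ be the Jacobi operator of the slices of $\cS_0$.

\begin{assertion}\label{jac}
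If $f$ is decaying and $\int f\nu_3\,dA=0$ on every slice, then $Lw=f$ has a smooth, asymptotically affine solution on $\cS_0$.
\end{assertion}

\begin{proof}
Each slice has four asymptotically cylindrical ends. For small $\mu>0$, the operator $L$ is Fredholm between the H\"older spaces of functions that grow at most like $e^{\mu T}$, and its range is the annihilator of the Jacobi fields that are $O(e^{-\mu T})$. This is the standard theory on cylindrical ends \cite{LM}.

As in \cite{MR}, the Gauss map turns $Lw=0$ into $(\Delta+2)w=0$ on the four-punctured sphere. A bounded solution extends across the punctures, so it is a linear function of the normal. It tends to zero on all four wings exactly when it is a multiple of $\nu_3$. Thus the range of $L$ is the annihilator of $\nu_3$.

Near a given $s_0$, identify the slices by diffeomorphisms that preserve $(T,\varphi)$ on the wings. Choose a closed complement of the kernel at $s_0$, and a compactly supported $f_0$ with $\int f_0\nu_3\,dA\ne0$. The map $(w,\lambda)\mapsto Lw+\lambda f_0$, with $w$ in this complement and $\lambda\in\R$, is an isomorphism for $s$ near $s_0$. The preimage of $f$ depends smoothly on $s$, and it has $\lambda=0$ by orthogonality.

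On a wing, $L$ differs from $\partial_T^2+k_0^2\partial_\varphi^2$ by an operator with exponentially decaying coefficients. So for small $\mu$ the function $(\partial_T^2+k_0^2\partial_\varphi^2)w$ is decaying. Expanding in Fourier series in $\varphi$, we find that the mean of $w$ is affine in $T$ up to a decaying term, and that the rest of $w$ is decaying. Since $L$ contains no $s$-derivatives, the local solutions can be combined by a partition of unity on $\gamma$.
\end{proof}

Fix a vector field $V$ along $\cS_0$ which has no $s$-component, is transverse to $\cS_0$, and equals $\mathbf n$ on the wings. We look for formal power series
\[
\cS=\{p+v(p)V(p)\mid p\in\cS_0\},\qquad v=\sum_{n\ge1}\ell^nv_n,\qquad k=\sum_{n\ge0}\ell^nk_n(s).
\]
The pair $(v,k)$ is \emph{admissible} if on each wing the height $Y=b+r_0+v$ has the form
\begin{equation}\label{adm}
Y=\ell^{-1}\hat u(\ell T,s,\ell)+\sum_{n\ge0}\ell^nr_n(T,\varphi,s).
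\end{equation}
Here the $r_n$ are decaying, and $\hat u(t,s,\ell)$ is a formal power series in $(t,\ell)$ with smooth coefficients in $s$. We require that $\hat u$ solve the $g$-minimal surface equation for graphs $y=u(t,s)$, and that for $\ell=0$ it be the Taylor series of $u^0$.

The minimal surface equation can be solved for $u_{tt}$. So $\hat u$ is determined by its Cauchy data $(\hat u,\hat u_t)|_{t=0}$, which may be any two series divisible by $\ell$. The data $(\ell b,0)$, with $r_n=0$ and $k_n=0$ for $n\geq1$, give a first admissible pair, after $v$ is extended arbitrarily from the wings to $\cS_0$.

Adding $(\ell^{n+1}b_1,\ell^nc_1)$ to the Cauchy data, where $n\ge1$, changes $\hat u$ by $\ell^{n+1}b_1+\ell^nc_1t$ plus a multiple of $\ell^nt^2$. It therefore changes $Y$ by $\ell^n(b_1+c_1T)+O(\ell^{n+1})$. We conclude:
\begin{itemize}
\item[$(*)$] If $w$ is asymptotically affine and $n\ge1$, then any admissible $v$ can be changed by $\ell^nw+O(\ell^{n+1})$ so that it remains admissible.
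\end{itemize}

\begin{assertion}\label{formal}
There is an admissible pair for which $\cH=0$ as a formal power series in $\ell$.
\end{assertion}

\begin{proof}
Consider any admissible pair. On a wing, $\cH$ is a smooth function of $s,\ell,\ell T,\ell Y$ and of the first and second derivatives of $Y$ under $\partial_T$ and $k\partial_\varphi+\ell\partial_s$. It vanishes formally if the $r_n$ are deleted from \eqref{adm}. The coefficients of the first term of \eqref{adm} are polynomials in $T$, and the leading one is $b(s)$. It follows that all coefficients $\cH_n$ of $\cH$ are decaying.

In the same way, the coefficients of the $N^i$ grow at most polynomially, while $\Omega=\pm Y_\varphi\,dT\wedge d\varphi$ has decaying coefficients. Apply \eqref{cons} to truncations of $(v,k)$, compare powers of $\ell$, and let $\theta$ increase to $1$. We obtain the formal identity
\begin{equation}\label{I}
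\ell\,\frac{dI}{ds}=\int_{\cS_s}\sqrt g\,\cH\,\Omega,\qquad\text{where } I(s)=\int_{\cS_s}N^3\,\Omega .
\end{equation}

We show by induction on $n\ge 1$ that we can arrange
\[
\cH=O(\ell^n),\qquad I=1+O(\ell^n).
\]
For $n=1$ this follows from \eqref{J} and the choice of $k_0$. Suppose that it holds for $n$. The left side of \eqref{I} is $O(\ell^{n+1})$, so $\int\cH_n\nu_3\,dA=0$ on every slice.

If $(v,k)$ is changed at order $\ell^n$, then the coefficients of $\ell^n$ in $\cH$ and $I$ change by the linearizations of these quantities at $\ell=0$. These linearizations contain no $s$-derivatives. In particular, changing $v$ by $\ell^nw+O(\ell^{n+1})$ changes $\cH_n$ by $-L(w\langle V,\nu\rangle)$, where $\langle V,\nu\rangle$ tends exponentially to $1$ on the wings. By Assertion~\ref{jac} and $(*)$, we can make $\cH_n=0$.

Now $I=1+\ell^nI_n(s)+O(\ell^{n+1})$. Let $\dot w$ be the velocity at $k=k_0$ of the family $k\mapsto\Sigma_{\alpha,k}$, written as graphs in the direction $V$. This function is asymptotically affine. Change $k$ by $\ell^n\kappa(s)$ and, using $(*)$, change $v$ by $\ell^n\kappa\dot w+O(\ell^{n+1})$. Each $\Sigma_{\alpha,k}$ is minimal in its own flat metric, so $\cH_n$ stays zero. By \eqref{J}, $I_n$ changes by $-2\kappa/k_0$. The choice $\kappa=k_0I_n/2$ completes the induction. Each coefficient of $v$, $k$, $\hat u$ and $\sum\ell^nr_n$ is changed only finitely many times, so the process defines an admissible pair.
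\end{proof}

\subsection{Completion of the proof of Proposition~\ref{des}.}

We realize the formal solution by Borel's lemma, which also holds for series with coefficients in the Fr\'echet space of decaying functions. Choose a smooth $k(s,\ell)$ with the given series. On each wing choose $u=u^0+\ell\tilde u(t,s,\ell)$ with Taylor series $\hat u$, where $\tilde u$ vanishes for $t\ge\rho/2$. Choose also a family $r(\cdot,\ell)$ of decaying functions, smooth in $\ell\ge0$, with Taylor series $\sum\ell^nr_n$. Multiplying $r$ by $\chi(4\ell T/\rho)$ preserves these properties, so we may assume that $r=0$ for $\ell T\ge\rho/2$. Define the wings by
\[
Y=\ell^{-1}u(\ell T,s,\ell)+r .
\]
On a compact part of $\cS_0$ overlapping the wings, take any smooth realization of $v$, and join it to the wings with a fixed cutoff in $T$.

By continuity, $\ell^{-1}\int_\gamma k(s,\ell)\,ds\in2\pi\mathbb Z$ for a sequence $\ell\to0$. For these values the phase $\Phi\colon\gamma\to\R/2\pi\mathbb Z$ exists, and it is unique up to an additive constant. Then \eqref{real} is a smooth surface $\Sigma^\ell\subset W$, which agrees with the four half-sheets for $t\ge\rho/2$.

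Fix a large $T_1$. After dilation by $1/\ell$, the part of $\Sigma^\ell$ in $\{|x|\le 2T_1\ell\}$ is locally smoothly close to a piece of a Scherk surface. The part in $\{|x|\ge T_1\ell\}$ consists of the graphs
\begin{equation}\label{wing}
y=u(t,s,\ell)+\ell\,r(t/\ell,\Phi(s),s,\ell).
\end{equation}
These satisfy $|y|\le C(t^2+\ell)$, so they lie in disjoint sectors. Their slopes are $O(\rho+\ell+1/T_1)$, and their derivatives of order $m$ are $O(t^{1-m})$. Hence $\Sigma^\ell$ is embedded and connected, it has positive genus, and its area tends to that of the four half-sheets.

Replace the half-sheets of $S$ by $\Sigma^\ell$, and keep the disks. We verify the hypotheses of Lemma~\ref{corr} with $\ve=\ell$ and $\varrho=\min\{1,\ell+\dist(\cdot,\gamma)\}$.

On compact parts of $\cS_0$, the function $\cH$ is smooth in $\ell$ and has zero Taylor series. On a wing,
\[
\cH=\ell\,H[u](\ell T,s,\ell)+\mathcal E,
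\]
where $H[u]$ is the mean curvature of the graph of $u$. By the mean value theorem, $\mathcal E$ is a family of decaying functions which is smooth in $\ell$, since differentiation in $\ell$ introduces only powers of $T$. Its Taylor series is zero, so all its derivatives are $O(\ell^n)$ for every $n$. The function $H[u](t,s,\ell)$ vanishes for $\ell=0$ and has zero Taylor series along $t=\ell=0$. So all its derivatives in $(t,s)$ are $O(\ell(t+\ell)^n)$ for every $n$. Thus the mean curvature of $\Sigma^\ell$ is negligible. The disks are minimal.

Away from the disks, (G) follows from the description of $\Sigma^\ell$. The graphs \eqref{wing} are uniformly transverse to the disks if $\rho$ is small and $T_1$ is large, and each of them meets each disk in one arc. It remains to consider points at distance $O(\ell)$ from a triple point $p$.

Pass to a subsequence along which $\Phi$ converges at each of the finitely many triple points. After dilation by $1/\ell$ at $p$, the surface $\Sigma^\ell$ converges smoothly to a Scherk surface $\Sigma$, and the disk converges to its tangent plane $C$. Adding a constant to $\Phi$ translates $\Sigma$ along its axis, which is transverse to $C$. By Sard's theorem we can choose this constant so that $\Sigma$ is transverse to $C$ at all the triple points. Then (G) holds, and the double curves are as described in item~2.

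Lemma~\ref{corr} now gives $S_\ell$ and $\psi_\ell$, without changing the double curves. This proves the proposition. \qed

\section{The proof of Theorem~\ref{closed}.}\label{sec5}

We proceed in five steps. Throughout, $\ve>0$ is small, and constants do not depend on $\ve$.

\medskip
\noindent{\sc Step 1:} {\bf A motion of four lines.}
For $(a,b)\in\R^2$, consider the lines $\{y_j=a\}$, $j=0,1,2$, and $\{y_3=b\}$ in the $x$-plane. The first three bound a triangle with vertices $-2an_j$. So three of the four lines are concurrent exactly when $(a,b)$ lies on one of the following \emph{walls}, labelled by the indices of those lines:
\begin{align*}
023:&\quad b=2a\cos(\pi/3+\beta), & 012:&\quad a=0,\\
013:&\quad b=2a\cos(\pi/3-\beta), & 123:&\quad b=-2a\cos\beta .
\end{align*}
The segment from $(1,0)$ to $(-\frac14,1)$ misses the wall $123$, and crosses $023$, $013$, $012$ in this order. Fix a smooth path $\mathbf p\colon[0,1]\to\R^2$ that runs along this segment and back, and equals $(1,0)$ outside $(\frac15,\frac35)$. We choose it to meet the walls at exactly six times, and to be affine with nonzero velocity near each of them. The crossings occur in the order
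\begin{equation}\label{word}
023,\quad013,\quad012,\quad012,\quad013,\quad023 .
\end{equation}

\medskip
\noindent{\sc Step 2:} {\bf An immersed surface.}
Divide $Z-K$ into compact intervals $I$ with disjoint interiors, forming a locally finite family in $Z-K$, such that $|I|\le\min\{1,\dist(I,K)\}$. For each end point $\zeta$, let $r_\zeta$ be $\frac1{20}$ of the length of the shorter adjacent interval, and put
\[
\tau_\zeta=r_\zeta\,e^{-1/(\ve r_\zeta)},\qquad D_\zeta=4\tau_\zeta\log(r_\zeta/\tau_\zeta).
\]
Then $\tau_\zeta\le\ve D_\zeta$, and $D_\zeta\le C_n\ve r_\zeta^n$ for every $n$.

On $I=[\zeta,\zeta']$ let $\vartheta=(z-\zeta)/|I|$. Define $D(z)$ to be $D_\zeta$ for $\vartheta\le\frac35$ and $D_{\zeta'}$ for $\vartheta\ge\frac45$, and interpolate with a fixed cutoff function of $\vartheta$. Put $(a(z),b(z))=D(z)\,\mathbf p(\vartheta)$. On $K$ put $D=a=b=0$. These functions are smooth on $Z$. We write $a_0=a_1=a_2=a$ and $a_3=b$.

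Start with the four graphs $y_j=u_j(t,z)=a_j(z)$ over the planes $P_j$. At each $\zeta$ we insert a trinoid in the first three. Let $R=(t^2+(z-\zeta)^2)^{1/2}$. For $j=0,1,2$ and $r_\zeta/4\le R\le2r_\zeta$, redefine
\[
u_j=D_\zeta+\chi(R/r_\zeta)\Big(\tau_\zeta\,h\big(t/\tau_\zeta,(z-\zeta)/\tau_\zeta\big)-D_\zeta\Big).
\]
Replace the three disks $\{R<r_\zeta/4\}$ by the corresponding compact part of $\zeta+\tau_\zeta\cT$, which lies in $\B(\zeta,r_\zeta/2)$. Put $d(z)=\min\{1,\dist(z,K)\}$. By \eqref{end}, the parts that remain graphs satisfy
\begin{equation}\label{est}
|\nabla^mu_j|\le C_{m,n}\,\ve\,d(z)^n\quad(m,n\ge0),\qquad\qquad|u_j-a_j(z)|\le C\ve\,(|t|+D(z)).
\end{equation}

Next we make the mean curvature of each graph vanish to infinite order along $t=0$. Let $\sum_{n\ge2}c_n(z)t^n$ be the formal solution of the Euclidean minimal surface equation with the Cauchy data of $u_j$ on $t=0$, minus the Taylor series of $u_j$. The $c_n$ vanish wherever $u_j$ is minimal near $(0,z)$. In particular they vanish for $r_\zeta/4<|z-\zeta|<r_\zeta$, and we extend them by zero to $|z-\zeta|\le r_\zeta/4$. Each $c_n$ is a smooth function of finitely many derivatives of $u_j$, and is zero when these are zero. So each $c_n$ satisfies estimates of the first type in \eqref{est}. Add to $u_j$ the Borel sum
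\[
\sum_{n\ge2}c_n(z)\,t^n\chi(L_nt).
\]
The numbers $L_n\to\infty$ can be chosen independently of $\ve$ so that \eqref{est} still holds.

Let $S_0$ be the resulting properly immersed surface in $\R^3-K$. It is connected as a set. In $\B(\zeta,r_\zeta)$ it coincides with $\zeta+\tau_\zeta(\cT\cup P_3)$. Over each interval on which $\mathbf p$ is affine near a crossing, it consists of pieces of four planes.

\medskip
\noindent{\sc Step 3:} {\bf Making it minimal.}
We apply Lemma~\ref{corr} with the Euclidean metric and
\[
U=\R^3-K,\qquad\varrho=\min\{1,|x|+D(z)\}.
\]
The function $\varrho$ is $2$-Lipschitz and vanishes on $K$. The mean curvature of the $j$-th graph, extended by zero over the deleted disks, is a smooth function on $P_j$. It is $O(\ve)$ in every $C^m$ and vanishes to infinite order on $t=0$. By Taylor's theorem it is negligible.

To check (G), let $p=(x,z)\in\operatorname{supp}H$. For every $\zeta$ we have $|p-\zeta|\ge r_\zeta\ge\varrho(\zeta)$, and so $\varrho(p)\le3|p-\zeta|$. If $c\le\frac16$, then $B_p$ misses all the balls $\B(\zeta,r_\zeta/2)$, and meets $S_0$ only in the graphs. Suppose that three graphs meet $B_p$. By \eqref{est}, for these three indices,
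\[
|y_j(p)-a_j(z)|\le C(c+\ve)\big(|x|+D(z)\big).
\]
Any two of the $n_j$ are independent. So for small $c$ and $\ve$ we get $|x|\le CD(z)$, and in particular $D(z)>0$. It then follows that $\mathbf p(\vartheta)$ is within $C(c+\ve)$ of a wall. But near such heights $S_0$ consists of planes, contrary to $p\in\operatorname{supp}H$. Hence at most two graphs meet $B_p$. After dilation, the functions $y_i-u_i$, $y_j-u_j$ and $z$ are coordinates as required in (G).

We obtain a surface $S_1$ which is minimal for $e^{2\psi_0}\langle,\rangle$. Since $\psi_0$ is negligible, it extends by zero to a smooth function on $\R^3$ that vanishes to infinite order on $K$, and $\|\psi_0\|_{C^m}\le C_m\ve$.

The multiple points of $S_1$ are those of $S_0$. By \eqref{end} and \eqref{est} they lie in a region
\[
\mathcal N=\{|x|<C_0D(z)\}.
\]
In the balls $\B(\zeta,r_\zeta)$ they are described by Lemma~\ref{trinoid}. Between consecutive balls, graphs $i$ and $j$ meet transversely in one arc which is a graph over $Z$. We call it the \emph{strand} $ij$. By the argument just given, triple points occur only where the sheets are planes. So over each $I$ there are exactly six, in the order \eqref{word}. At each of them the three planes are $O(\ve)$-close to the corresponding $P_j$, and their normals are independent because $\mathbf p$ crosses the wall transversely. Thus $S_1$ is in general position. We fix $\ve$ so small that Lemma~\ref{cap} applies at the triple points $013$ and $012$, and that $(C_m+1)\ve<\eta$.

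\medskip
\noindent{\sc Step 4:} {\bf Removing the self-intersections.}
We apply Proposition~\ref{des} in three rounds, working in the slabs over the components of $Z-K$. In each round we treat a family of disjoint simple loops which is locally finite in $\R^3-K$. We use disjoint thin tubes contained in $\mathcal N$, also locally finite. Since the metrics are conformal to $\langle,\rangle$, the angles in Proposition~\ref{des} are the Euclidean ones.

\emph{First round.} Let $I=[\zeta,\zeta']$. By Lemma~\ref{trinoid}, the strands $13$ and $23$ over $I$ are joined to each other just above $\zeta$ and just below $\zeta'$. They form a closed double curve over the interior of $I$. It is a simple loop, because there is no triple point $123$. Desingularize these loops for all $I$. This removes the strands $13$ and $23$ and the triple points $023$ and $013$. At each point $013$, Lemma~\ref{cap} for $(P_1,P_3,P_0)$ shows that the upward branches of the strands $01$ and $03$ are now joined to each other, and so are the downward branches.

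\emph{Second round.} The parts of the strands $01$ and $03$ between the two points $013$ over $I$ now form a closed double curve. By \eqref{word}, the only triple points on it are the two points $012$, and it passes once through each of them, along the strand $01$. So it is a simple loop. Desingularize these loops for all $I$. No triple points remain.

Let $p$ be one of the points $012$ over $I$. At the height of $p$, the strands $13$, $23$, $01$ and $03$ have been removed. So all double points at this height lie in the disk corresponding to $p$. By Lemma~\ref{cap} for $(P_0,P_1,P_2)$, in this disk the downward branches of the strands $02$ and $12$ are joined to each other, and so are the upward branches. Therefore \emph{no double curve goes from height $\zeta$ to height $\zeta'$}.

\emph{Third round.} The double curves now form a properly embedded one-dimensional submanifold of $\R^3-K$, contained in $\mathcal N$. Each component lies over the union of two adjacent intervals, so it is compact. The components are thus a locally finite family of disjoint simple loops without triple points. Desingularize all of them.

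The result is a properly embedded surface $M\subset\R^3-K$. It is connected, since in each tube a connected set has been replaced by a connected set that agrees with it near the boundary.

Number the tubes of the three rounds by distinct integers $i\ge1$, say using one residue class modulo $3$ for each round. We choose each tube $W_i$ thin enough, and then its parameter $\ell$ small enough, that the conformal change $\psi_i$ and the new surface $S^{(i)}$ in $W_i$ satisfy
\begin{equation}\label{small}
\|\psi_i\|_{C^{m+i}}<2^{-i}\ve,\qquad\operatorname{Area}(S^{(i)})<2^{-i}\dist(W_i,K)^3 .
\end{equation}
Then $\psi=\psi_0+\sum_i\psi_i$ converges with all derivatives. It vanishes to infinite order on $K$ and satisfies $\|\psi\|_{C^m}<\eta$. The surface $M$ is minimal for $g=e^{2\psi}\langle,\rangle$.

Over each $I$, the third round treats at least the loop formed by the strands $02$ and $12$ between the two points $012$. This gives a subsurface of $M$ of positive genus in $\mathcal N$ over the interior of $I$. Every neighborhood of a boundary point of $K$ contains infinitely many of these disjoint subsurfaces. This proves item~3.

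\medskip
\noindent{\sc Step 5:} {\bf Tangent cones and stationarity.}
Let $p_n\in K$ and $\lambda_n\to0$. We claim that $(M-p_n)/\lambda_n$ converges to $\mathcal C$ as a varifold.

The rescaled regions $\mathcal N$ collapse to $Z$, and $\tau_\zeta/\lambda_n\to0$ uniformly for $|\zeta-p_n|=O(\lambda_n)$. Hence, by \eqref{end}, \eqref{est} and the negligibility of the correction in Step~3, the convergence is smooth and of multiplicity one on compact subsets of $\R^3-Z$.

It remains to see that no area concentrates on $Z$. Apart from a piece of area $O(\tau_\zeta^2)$ at each $\zeta$, the surface $S_1$ consists of four graphs of bounded slope. Together with \eqref{small}, this gives, for $p\in K$, $0<\sigma<1$ and small $\lambda$,
\[
\operatorname{Area}\big(M\cap\B(p,\lambda)\cap\{|x|<\sigma\lambda\}\big)\le C\sigma\lambda^2+C\lambda^3 .
\]
The claim follows. It gives item~2 and the local finiteness of the area.

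Finally, let $X$ be a compactly supported vector field on $\R^3$. For small $\lambda$, cover $K\cap\operatorname{supp}X$ by $O(1/\lambda)$ balls of radius $\lambda$ centered on $K$, with bounded overlap. Take functions $\theta_i$ supported in the doubled balls, with $|\nabla^m\theta_i|\le C_m\lambda^{-m}$, whose sum is $1$ near $K\cap\operatorname{supp}X$. Since $M$ is minimal, its first variation along $X$ is the sum of its first variations along the fields $\theta_iX$. The cone $\mathcal C$ is stationary, and the rescaled metrics converge to $\langle,\rangle$. So by the claim each term is $o(\lambda)$, uniformly in $i$. Letting $\lambda\to0$ shows that the first variation vanishes. This proves item~1, and completes the proofs of Theorems~\ref{closed} and~\ref{main}. \qed

\section{Singular minimal surfaces in closed three-manifolds.}\label{sec6}

\begin{corollary}
Every closed three-manifold $N$ carries a smooth metric for which there is a compact subset that is a smooth embedded minimal surface without boundary away from one point, and has infinite genus in every neighborhood of that point.
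\end{corollary}

\begin{proof}
Let $M$ be as in Theorem~\ref{main}, and choose a ball centered at $\vec 0$ whose boundary is transverse to $M$. The circles of intersection bound pairwise disjoint disks outside the ball. Attach these disks to the part of $M$ inside the ball, and smooth the corners. We obtain a bounded, properly embedded surface $M'\subset\R^3-\{\vec0\}$ that agrees with $M$ near $\vec0$.

Embed a larger ball containing $M'$ in $N$, and choose a metric on $N$ that agrees near $\vec0$ with the one in Theorem~\ref{main}. The mean curvature $H$ of $M'$ has compact support in $M'$. Let $d$ be the signed distance to $M'$ near this support, and extend $H$ to be constant along normal geodesics. For small $\lambda>0$, the function $-\frac12\chi(d/\lambda)\,d\,H$ extends by zero to a smooth function on $N$ that solves \eqref{conf} on $M'$. The corresponding conformal metric makes $M'$ minimal.
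\end{proof}

\begin{thebibliography}{99}

\bibitem{CS} H. I. Choi and R. Schoen, The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature, \emph{Invent. Math.} 81 (1985), 387--394.

\bibitem{DHLS} C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor, Stationary varifolds with singularities II, arXiv:2609.20647.

\bibitem{DHS} C. De Lellis, J. Hirsch and L. Spolaor, Stationary and stable varifolds with singularities, preprint, 2025.

\bibitem{GL} R. Gulliver and H. B. Lawson, The structure of stable minimal hypersurfaces near a singularity, \emph{Proc. Sympos. Pure Math.} 44 (1986), 213--237.

\bibitem{HS} A. Halavati and L. Spolaor, On cylindrical singularities of minimal hypersurfaces, arXiv:2610.10754.

\bibitem{JM} L. P. Jorge and W. H. Meeks III, The topology of complete minimal surfaces of finite total Gaussian curvature, \emph{Topology} 22 (1983), 203--221.

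\bibitem{K1} N. Kapouleas, Complete embedded minimal surfaces of finite total curvature, \emph{J. Differential Geom.} 47 (1997), 95--169.

\bibitem{K2} N. Kapouleas, Doubling and desingularization constructions for minimal surfaces, arXiv:1012.5788.

\bibitem{LM} R. B. Lockhart and R. C. McOwen, Elliptic differential operators on noncompact manifolds, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 12 (1985), 409--447.

\bibitem{MPR} W. H. Meeks III, J. P\'erez and A. Ros, Local removable singularity theorems for minimal laminations, \emph{J. Differential Geom.} 103 (2016), 319--362.

\bibitem{MPT} W. H. Meeks III, J. P\'erez and G. Tinaglia, Constant mean curvature surfaces, arXiv:1605.02512.

\bibitem{MR} S. Montiel and A. Ros, Schr\"odinger operators associated to a holomorphic map, in \emph{Global Differential Geometry and Global Analysis}, Lecture Notes in Math. 1481, Springer, 1991, 147--174.

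\bibitem{S} L. Simon, Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$, \emph{Ann. of Math.} 197 (2023), 1205--1234.

\bibitem{W} G. B. Whitham, Two-timing, variational principles and waves, \emph{J. Fluid Mech.} 44 (1970), 373--395.

\end{thebibliography}
\end{document}
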